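\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{defi}[lem]{Definition}
\newtheorem*{nb}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\q}[1]{\mathcal{#1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\nn}[1]{\langle\!\langle #1\rangle\!\rangle}

\title{\textbf{On prescribed blow-up sets of any codimension for the semilinear heat equation}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every compact real-analytic submanifold of $\R^N$, of any positive codimension, is the exact blow-up set of a positive solution of $\partial_tu=\Delta u+u^p$ in a tubular neighborhood, with smooth and bounded Dirichlet data. This holds for all $p>1$, with an explicit profile. In particular, all knot types occur in $\R^3$. We also show that once the domain and the boundary data are fixed, a generic analytic sphere of dimension larger than $N/2$ is not a blow-up set of finite order.
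\end{abstract}

\section{Introduction}

This paper is about the shape of the set on which a solution of
\begin{equation}\label{equ}
\partial_tu=\Delta u+|u|^{p-1}u\quad\mbox{in }\Omega\times(0,T)
\end{equation}
becomes singular. Here $p>1$, $N\ge2$ and $\Omega\subset\R^N$ is open. When $\Omega$ has a boundary, we add the condition
\begin{equation}\label{bc}
u=g\quad\mbox{on }\partial\Omega\times(0,T).
\end{equation}
The \emph{blow-up set} consists of the points $a\in\overline\Omega$ such that $u$ is unbounded in every neighborhood of $(a,T)$. We write $\alpha=\frac1{p-1}$ and $\kappa=\alpha^\alpha$.

For nonnegative solutions in $\R^N$ with $(N-2)p<N+2$, the behavior near a blow-up point $a$ is described by
\[
w_a(y,s)=(T-t)^\alpha u(x,t),\qquad y=\frac{x-a}{\sqrt{T-t}},\quad s=-\log(T-t).
\]
Giga and Kohn \cite{GK} proved that $w_a\to\kappa$. Unless $u$ is constant in space, the next term is governed by a nonnegative form of even degree, and $a$ is isolated when this form vanishes only at the origin (Vel\'azquez \cite{V1,V2}). A blow-up set of positive dimension thus requires a degenerate profile at each of its non-isolated points. This raises the following question:

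\medskip
\noindent\emph{Which submanifolds of $\R^N$ are blow-up sets? Can a solution blow up exactly on an ellipsoid with three different axes, or on a knot in $\R^3$?}

\subsection{The realization question: earlier work and obstacles}

Several restrictions are known. In one dimension, blow-up points are isolated (Chen and Matano \cite{CM}). In the subcritical range, the blow-up set of a nonconstant solution has locally finite $(N-1)$-dimensional measure \cite{V3}. Zaag \cite{Z1,Z2} proved $C^1$ and then $C^2$ regularity of the set under a hypothesis on the profile; see also \cite{GNZ}. Merle and Zaag \cite{MZ1} constrained its shape near non-isolated points with a flat profile.

Examples are much rarer. Finite sets can be prescribed (Merle \cite{M}), and radial solutions can blow up on spheres \cite{GK}. The examples of positive dimension that we know in the literature all come from a symmetry which lowers the number of variables; compare the introduction of \cite{MZ1}. In control theory, Lin and Zaag \cite{LZ} prescribe one blow-up point inside the control region, and Le Balc'h and Souplet \cite{LS} obtain regional or global blow-up.

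For other equations the question is better understood. Blow-up surfaces or compact blow-up sets can be prescribed for nonlinear wave equations \cite{KL,KV,CMZ} and for a Schr\"odinger equation with a source \cite{CHM}. These equations can be solved backward from the singular time, which is not possible for \eqref{equ}. For mean curvature flow, Tsiamis \cite{Ts} prescribes singular sets after perturbing the ambient metric.

The obstacle for \eqref{equ} is the following. Blow-up at one given point and time is a condition of finite codimension, which is usually met by tuning parameters in the initial data. On a submanifold $\Gamma$, there is one such condition for each $a\in\Gamma$. An initial correction with frequency $\xi$ along $\Gamma$ is damped by a factor like $e^{-T|\xi|^2}$, whereas the errors created by the nonlinearity decay only exponentially in $|\xi|$. We will therefore tune the boundary data as well.

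\subsection{Main results}

Our first result answers the question for analytic submanifolds and the Dirichlet problem with free data.

\begin{thm}[Blow-up on a prescribed analytic submanifold]\label{th1}
Let $p>1$. Let $\Gamma\subset\R^N$ be a nonempty compact real-analytic submanifold without boundary, of codimension $d\ge1$, and let $m\ge5(d+3)$ be even. For every small enough $\eps>0$, put
\[
\Omega=\{x:\dist(x,\Gamma)<\eps/4\},\qquad K=\eps^{2-m}.
\]
Then there are $T>0$ and a positive solution $u$ of \eqref{equ} such that:\\
(i) (Blow-up set) $u$ is $C^\infty$ on $(\overline\Omega\times[0,T])\setminus(\Gamma\times\{T\})$, and its blow-up set is exactly $\Gamma$. In particular, its boundary values $g$ are $C^\infty$ on $\partial\Omega\times[0,T]$.\\
(ii) (Space-time profile) With $D(x,t)=T-t+K\dist(x,\Gamma)^m$, we have
\begin{equation}\label{prof}
u(x,t)=\kappa D^{-\alpha}\bigl(1+O(D^{1/m})\bigr)\quad\mbox{as }D\to0.
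\end{equation}
(iii) (Final profile) $u(x,T)\sim\kappa\,[K\dist(x,\Gamma)^m]^{-\alpha}$ as $\dist(x,\Gamma)\to0$.
\end{thm}

\begin{nb}
Nothing is assumed about the topology of $\Gamma$ or of its normal bundle. Every compact smooth submanifold is isotopic to an analytic one \cite{W}. Hence every isotopy class contains a blow-up set. This covers all knots and links in $\R^3$, and Klein bottles in $\R^4$.
\end{nb}

\begin{nb}
The data $g$ are produced by the proof. We do not solve the realization problem for $\Omega=\R^N$ or for $g=0$. The lower bound on $m$ has not been optimized, and the logarithmic profile ($m=2$) is not covered.
\end{nb}

Our second result shows that the pair $(\Omega,g)$ cannot in general be chosen before $\Gamma$. We say that $u$ blows up \emph{with finite order} on a nonempty compact set $\q S\subset\Omega$ if there is an integer $M>1/T$ such that, for all $t\in[T-1/M,T)$, $x\in\Omega$ and $a\in\q S$,
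\begin{equation}\label{finite}
|u(x,t)|\le M\min\bigl\{(T-t)^{-\alpha},\,1+\dist(x,\q S)^{-M}\bigr\},\qquad |u(a,t)|\ge\frac{(T-t)^{-\alpha}}M.
\end{equation}
The solutions of Theorem \ref{th1} have this property.

Let $\q A$ be the Hilbert space of real functions $h=\sum h_l$ on $\mathbb S^k$, expanded in spherical harmonics, with $\sum e^{2l}\|h_l\|_{L^2}^2<\infty$. Its elements are real-analytic. For $R>0$, put
\[
\Gamma_h=\{(R+h(e))e:e\in\mathbb S^k\}\subset\R^{k+1}\times\{0\}\subset\R^N .
\]

\begin{thm}[Most shapes are excluded when the boundary data are fixed]\label{th2}
Let $p>1$ and $N/2<k<N$. Fix a smooth bounded domain $\Omega\supset\Gamma_0$, a continuous function $g$ on $\partial\Omega\times(0,\infty)$, and a small ball $\q U$ centered at $0$ in $\q A$. Consider the $h\in\q U$ for which some classical solution of \eqref{equ}--\eqref{bc}, with any initial data and any $T$, blows up with finite order on $\Gamma_h$. These $h$ form a meager subset of $\q U$.
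\end{thm}

\begin{nb}
Theorem \ref{th2} applies to hypersurfaces as soon as $N\ge3$, and it includes the case $g=0$.
\end{nb}

\subsection{Extensions to other nonlinearities}

The proof of Theorem \ref{th1} also covers the ignition and touchdown models.

\begin{coro}[Exponential and singular sources]\label{cor3}
Let $\Gamma$ and $m$ be as in Theorem \ref{th1}. For small $\eps$, with $\Omega$ and $D$ defined as there and a suitable $T>0$, the following solutions exist, and are smooth up to time $T$ away from $\Gamma$:\\
(i) a solution of $\partial_tu=\Delta u+e^u$ with $u=-\log D+O(D^{1/m})$;\\
(ii) for each $r>0$, a positive solution of $\partial_tu=\Delta u-u^{-r}$ with $u^{r+1}=(r+1)D(1+O(D^{1/m}))$.\\
Thus $\Gamma$ is the exact blow-up set in (i) and the exact quenching set in (ii).
\end{coro}

The paper is organized as follows:\\
- Section \ref{secfor} derives the ansatz and relates it to the method of Merle and Zaag \cite{MZ2};\\
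- Section \ref{secset} sets up the equation and the norms;\\
- Section \ref{seclin} solves the linear problem, with the vanishing conditions on $\Gamma$;\\
- Section \ref{secnl} estimates the nonlinear term;\\
- Section \ref{secmain} proves the results stated above;\\
- Section \ref{sectech} contains the postponed proofs.

\section{Formal derivation of the profile}\label{secfor}

Our ansatz resembles that of Merle and Zaag \cite{MZ2}, who constructed a cross-shaped profile at a single blow-up point. They control $u$ by looking at $w_a$ for every center $a$. Each $w_a$ follows a time shift of the orbit $\psi(s)=\kappa(1+e^s)^{-\alpha}$. The shift is determined by a polynomial in $a$ which vanishes to high order, and the error is measured in units of $\psi'$, that is, as an error on the shift. In the original variables, this reads
\[
u(x,t)\approx\kappa\,(T-t+G(x))^{-\alpha}.
\]
Their first candidate for $G$ is a multiple of $x_1^2x_2^2$, which vanishes on two lines. They add a term of degree six in order to isolate the origin. We keep the degenerate directions instead, and take $G=K\dist(\cdot,\Gamma)^m$. Flat profiles go back to \cite{HV,BK}, and an ansatz with a very flat $G$ is also the basis of \cite{CMZ,CHM}.

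To measure the error on the shift directly, we use the classical unknown $V$ given by $u=\kappa V^{-\alpha}$. For positive $u$, equation \eqref{equ} is equivalent to
\begin{equation}\label{eqV}
\partial_tV=\Delta V-1-\beta\frac{|\nabla V|^2}V,\qquad\beta=\frac p{p-1}.
\end{equation}
For $V=D$ we have $|\nabla V|/V\le C(T-t)^{-1/m}$. This is much smaller than the critical size $(T-t)^{-1/2}$. So \eqref{eqV} should behave as a perturbation of the linear heat equation, as long as $V-D$ is small compared with $D$. This requires that, at time $T$ and at every point of $\Gamma$, the normal Taylor coefficients of $V-D$ of order less than $m$ vanish. Vanishing conditions of this kind are used at a single point in \cite{HNW}.

The following statement makes this rigorous.

\begin{prop}[Prescribed zero set for $V$]\label{propV}
Let $\beta\in\R$, and let $\Gamma$ and $m$ be as in Theorem \ref{th1}. For small $\eps$, there are $T>0$ and a solution $V$ of \eqref{eqV}, smooth on $(\overline\Omega\times[0,T])\setminus(\Gamma\times\{T\})$, such that
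\[
D/2\le V\le2D\quad\mbox{and}\quad|V-D|\le CD^{1+1/m}.
\]
\end{prop}

\section{Strategy and functional setting}\label{secset}

We work with functions that are analytic along $\Gamma$ and have finitely many normal derivatives. Their radius of analyticity decreases with the distance to $\Gamma$, as in the abstract Cauchy--Kovalevskaya theorem \cite{N}. This leaves room for corrections that grow away from $\Gamma$. We impose no initial or boundary condition. The data are read off from the solution at the end.

\subsection{Lifting the equation}

In order to use the Fourier transform along $\Gamma$, we lift the equation to a Euclidean space. Put $n=N+Nd$, and consider the bundle of normal frames
\[
\q F=\{\theta=(a,\nu)\in\Gamma\times\R^{N\times d}:\ \nu^T\nu=I,\ \nu\R^d\perp T_a\Gamma\}\subset\R^n .
\]
It is a compact analytic submanifold of $\R^n$. Let $B_r$ be the ball of radius $r$ in $\R^d$, and let $\Psi(\theta,y)=a+\nu y$. The group $O(d)$ acts orthogonally on $\R^n\times\R^d$ by $(a,\nu,y)\mapsto(a,\nu O^{-1},Oy)$. The word \emph{invariant} always refers to this action. Hats denote Fourier transforms in $\theta$.

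\begin{lem}[Lifted operators]\label{lemlift}
There are $r_0,\delta>0$ and smooth real coefficients $\fa_{ij},b,b'$ on $\R^n\times\overline{B_{r_0}}$ and $\omega$ on $\R^n$ with the following properties.\\
(i) $\Psi$ is a submersion from $\q F\times B_{r_0}$ onto $\{\dist(\cdot,\Gamma)<r_0\}$. Its fibers are the orbits of $O(d)$, and $\dist(\Psi(\theta,y),\Gamma)=|y|$.\\
(ii) If $r\le r_0$, $W\in C^2(\R^n\times B_r)$ and $W=V\circ\Psi$ on $\q F\times B_r$, then on $\q F\times B_r$,
\begin{align*}
(\Delta V)\circ\Psi&=\Delta_yW+\textstyle\sum\fa_{ij}\partial_{\theta_i}\partial_{\theta_j}W+b\cdot\nabla_\theta W+b'\cdot\nabla_yW,\\
|\nabla V|^2\circ\Psi&=|\nabla_yW|^2+\textstyle\sum\fa_{ij}\partial_{\theta_i}W\partial_{\theta_j}W.
\end{align*}
(iii) Each term on the right commutes with the action of $O(d)$. The function $\omega$ is invariant and equals $1$ on $\q F$.\\
(iv) Each coefficient $c$ satisfies $|\partial_y^\gamma\hat c(\xi,y)|\le C_\gamma e^{-10\delta|\xi|}$ for all $\gamma$.
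\end{lem}
\begin{proof}
The proof is given in Section \ref{seclift}.
\end{proof}

For $0<\eps\le r_0/3$, we look for $V$ in the form
\begin{equation}\label{scale}
V(\Psi(\theta,\eps y),T+\eps^2t)=\eps^2W(\theta,y,t),\qquad W=W_0+v,\qquad W_0=-t+|y|^m .
\end{equation}
In the rest of the construction $t\le0$, the coefficients are evaluated at $(\theta,\eps y)$, and $\nabla$, $\Delta$ act in $y$. Put
\[
A=\sum\fa_{ij}\partial_{\theta_i}\partial_{\theta_j},\qquad P=\partial_t-\Delta-\eps^2A.
\]
By Lemma \ref{lemlift}, $V$ solves \eqref{eqV} if $v$ is invariant and $Pv=F(v)$ for $\theta\in\q F$, where
\begin{equation}\label{defF}
F(v)=\Delta W_0+\eps^2b\cdot\nabla_\theta v+\eps b'\cdot\nabla W-\beta\,\frac{|\nabla W|^2+\eps^2\sum\fa_{ij}\partial_{\theta_i}v\,\partial_{\theta_j}v}W.
\end{equation}
Fix a radial $\chi\in C_c^\infty(B_1)$ equal to $1$ on $B_{1/2}$. We will solve
\begin{equation}\label{eqv}
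Pv=\chi(y)\omega(\theta)F(v)\quad\mbox{for all }\theta\in\R^n .
\end{equation}

\subsection{The analytic norms}

We use the same letter for a function of $\xi$ and for the corresponding Fourier multiplier in $\theta$. Put
\[
\Lambda=(1+\delta^2|\xi|^2)^{1/2},\qquad\lambda(y)=9-|y|-\tfrac12|y|^2 .
\]
Note that $1\le\lambda\le9$ on $B_3$. For a function $\varphi(\theta,y,t)$, define
\[
|\varphi|_i(y,t)=\|\Lambda^ie^{\lambda(y)\Lambda}\varphi(\cdot,y,t)\|_{L^2(\R^n)},\qquad\|\varphi\|_{i,r}=\bigl\||\varphi|_i\bigr\|_{L^2(B_r\times(-\infty,0))}.
\]
Tensors such as $\nabla^j\varphi$ carry the Euclidean norm, so these quantities are unchanged by $O(d)$. If $\varphi=c+\varphi_0$ with $c$ independent of $\theta$ and $\varphi_0\in L^2_\theta$, we set $|\varphi|_i=|c|+|\varphi_0|_i$.

Since $\Lambda$ is subadditive and $\Lambda^{-n}\in L^2(\R^n)$, Young's inequality gives, for $i\ge0$,
\begin{equation}\label{prod}
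\|\varphi\|_{L^\infty_\theta}\le C|\varphi|_n,\qquad|\varphi\tilde\varphi|_{n+i}\le C\bigl(|\varphi|_{n+i}|\tilde\varphi|_n+|\varphi|_n|\tilde\varphi|_{n+i}\bigr).
\end{equation}
We also have $|\Lambda(\xi+\eta)-\Lambda(\xi)|\le\delta|\eta|$. By Lemma \ref{lemlift}(iv), the coefficients and their $y$-derivatives therefore have bounded norms $|\cdot|_i$, and act boundedly by multiplication in each of these norms. This remains true if $\lambda$ is replaced by any number in $[0,9]$.

\begin{defi}[Spaces of solutions and of sources]\label{defX}
Put $\ell=m+d+1$, $\sigma=n+\ell$ and
\[
\fm(y,\xi)=\bigl(1+\Lambda(1+\Lambda|y|)^{-3}\bigr)^{1/2}.
\]
The spaces $X$ and $Y_0$ are defined by the norms
\begin{align*}
\|v\|_X&=\sum_{j\le\ell+2}\|\nabla^jv\|_{\sigma+\frac32-j,2}+\sum_{j\le\ell}\|\partial_t\nabla^jv\|_{\sigma-\frac12-j,2},\\
\|f\|_{Y_0}&=\|\fm^{-1}f\|_{\sigma,3}+\sum_{j\le\ell}\|\nabla^jf\|_{\sigma-\frac12-j,3}.
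\end{align*}
\end{defi}

Thus $X$ has $3/2$ more tangential derivatives than $Y_0$ in general, and two more where $|y|\le1/\Lambda$. Constants $C$ below do not depend on $\eps$ or on the length of the time interval.

\begin{lem}[Embeddings]\label{lememb}
Let $v\in X$.\\
(i) For $j\le m+1$, $\nabla^jv$ is continuous and
\[
\sup_{|y|\le1,\ t\le0}|\nabla^jv|_{\sigma-j-\frac{d-1}2}\le C\|v\|_X.
\]
In particular, $|\nabla^jv|_{n+i}\le C\|v\|_X$ there whenever $i,j\ge0$ and $i+j\le m+1$.\\
(ii) The function $\q E_v=\sum_{j\le\ell+1}|\nabla^jv|_{\sigma+1-j}$ satisfies
\[
\|\q E_v\|_{L^4((-\infty,0);L^2(B_1))}\le C\|v\|_X.
\]
\end{lem}
\begin{proof}
The proof is given in Section \ref{secemb}.
\end{proof}

\section{The linear problem}\label{seclin}

We first construct a right inverse of $P$, and then correct it so that the Taylor coefficients vanish on $\Gamma$.

\subsection{A right inverse for $P$}

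Let $L=L(d)\ge1$ be a constant, which will be fixed in Section \ref{seccarl}. Put
\[
q(z)=(L^2+|z|^2)^{1/2},\qquad\Phi(y,\xi)=q(\Lambda y)+\tfrac12\Lambda|y|^2,\qquad E=\Lambda^{\sigma+\frac32}e^{9\Lambda-\Phi}.
\]
Since $0\le q(z)-|z|\le L$, the weight $E$ is comparable to $\Lambda^{\sigma+3/2}e^{\lambda\Lambda}$. Let $\q D$ be the space of functions $w$ with $\hat w\in C_c^\infty(\R^n\times B_3\times\R)$. Norms and inner products without subscripts are those of $L^2(\R^n\times B_3\times\R)$.

\begin{prop}[Carleman estimate]\label{propcarl}
For small $\eps$ and all $w\in\q D$,
\[
\|\Lambda^{3/2}\fm w\|\le C\|E^{-1}P^*Ew\|.
\]
\end{prop}
\begin{proof}
The proof is given in Section \ref{seccarl}.
\end{proof}

Obtaining solvability from such an estimate is a standard use of duality \cite{H,FI}. Carleman weights depending on the frequency in the analytic directions were used by Tataru \cite{Ta} for unique continuation. For exact control of nonlinear heat equations in analytic spaces in one dimension, see \cite{LR}.

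\begin{lem}[Interior regularity]\label{lemreg}
Let $f\in Y_0$ be extended by zero for $t>0$. If $Ev\in L^2$ and $Pv=f$ on $\R^n\times B_3\times\R$, then $\|v\|_X\le C(\|Ev\|+\|f\|_{Y_0})$.
\end{lem}
\begin{proof}
The proof is given in Section \ref{secemb}.
\end{proof}

\begin{cor}[Solvability]\label{corR0}
For small $\eps$, there is a linear map $\q R_0:Y_0\to X$ with $P\q R_0f=f$ and $\|\q R_0\|\le C$.
\end{cor}
\begin{proof}
Let $\zeta\in\q D$ and $w=E^{-1}\zeta\in\q D$. By Proposition \ref{propcarl},
\[
|\langle f,\zeta\rangle|=|\langle Ef,w\rangle|\le C\|\fm^{-1}f\|_{\sigma,3}\|\Lambda^{3/2}\fm w\|\le C\|f\|_{Y_0}\|E^{-1}P^*\zeta\|.
\]
By the Riesz theorem, the closure of $E^{-1}P^*\q D$ in $L^2$ contains a unique $\tilde v$ such that $\langle f,\zeta\rangle=\langle\tilde v,E^{-1}P^*\zeta\rangle$ for all $\zeta\in\q D$. It is linear in $f$, and $\|\tilde v\|\le C\|f\|_{Y_0}$. Then $v=E^{-1}\tilde v$ solves $Pv=f$, and Lemma \ref{lemreg} applies.
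\end{proof}

\subsection{Cancellation of the Taylor coefficients}

The next statement is the counterpart, for all points of $\Gamma$ at once, of the usual choice of finitely many parameters.

\begin{prop}[A right inverse which is flat on $\Gamma$]\label{propR}
For small $\eps$, there is a linear map $\q R$ from real invariant elements of $Y_0$ to real invariant elements of $X$, with $\|\q R\|\le C$, such that $v=\q Rf$ satisfies
\begin{equation}\label{flat}
Pv=f,\qquad\partial_y^\gamma v(\theta,0,0)=0\quad\mbox{for all }\theta\in\R^n\mbox{ and }|\gamma|\le m.
\end{equation}
\end{prop}
\begin{proof}
Let $\q T$ be the space of families $\mu=(\mu_\gamma(\theta))_{|\gamma|\le m}$ with norm
\[
\|\mu\|_{\q T}=\sum_\gamma\|\Lambda^{\sigma-|\gamma|-\frac{d-1}2}e^{9\Lambda}\mu_\gamma\|_{L^2}.
\]
By Lemma \ref{lememb}(i), the map $\q Mv=(\partial_y^\gamma v(\cdot,0,0))_\gamma$ is bounded from $X$ to $\q T$.

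\medskip
\textbf{Step 1: An approximate corrector.} Choose points $k_l\in\R^d$ with $0<|k_l|\le\frac12$ such that the matrix $(k_l^\gamma)_{l,\,|\gamma|\le m}$ is square and invertible. This is possible because the monomials are linearly independent on every open set. For $\mu\in\q T$ and $t\le0$, define
\[
\widehat{\q C\mu}=\sum_lc_l(\xi)\,e^{\Lambda k_l\cdot y+\Lambda^2|k_l|^2t},\qquad\mbox{where }\sum_lc_l\,k_l^\gamma=\Lambda^{-|\gamma|}\hat\mu_\gamma .
\]
Then $(\partial_t-\Delta)\q C\mu=0$ and $\q M\q C\mu=\mu$. Since $\lambda\le9-|y|$, we have
\[
\int_{-\infty}^0\!\int_{B_3}\Bigl|e^{(\lambda+|y|/4)\Lambda}e^{\Lambda k_l\cdot y+\Lambda^2|k_l|^2t}\Bigr|^2dy\,dt\le C\Lambda^{-d-2}e^{18\Lambda}.
\]
Each $y$-derivative costs a factor $\Lambda$, and a time derivative costs $\Lambda^2$. Hence $\|\q C\mu\|_X\le C\|\mu\|_{\q T}$ and
\begin{equation}\label{corr}
\sum_{j\le\ell}\|e^{\Lambda|y|/4}\nabla^j\q C\mu\|_{\sigma+\frac32-j,3}\le C\|\mu\|_{\q T}.
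\end{equation}
The operator $A$ loses two tangential derivatives in the norms with radius $\lambda+|y|/4\in[0,9]$. Moreover, $\fm^{-1}\le C\Lambda^{-1/2}e^{\Lambda|y|/4}$. So \eqref{corr} gives
\[
\|A\q C\mu\|_{Y_0}\le C\|\mu\|_{\q T}.
\]
This is where the extra half derivative near $y=0$ is needed.

\medskip
\textbf{Step 2: Exact cancellation.} For every $\mu$, the function
\[
v=\q R_0f+\q C\mu+\eps^2\q R_0A\q C\mu
\]
solves $Pv=f$, and $\q Mv=\q M\q R_0f+(I+\eps^2\q M\q R_0A\q C)\mu$. For small $\eps$, the last operator is invertible on $\q T$ by a Neumann series. We choose $\mu$ so that $\q Mv=0$.

Finally, if $f$ is real and invariant, we replace $v$ by the average of $\re v$ over $O(d)$. This preserves \eqref{flat} and does not increase the norm.
\end{proof}

\section{Control of the solution near every point of $\Gamma$}\label{secnl}

We now fix $\eps$ such that Proposition \ref{propR} holds. We work on $B_1\times(-T_1,0)$, where $T_1\le1$ will be chosen small. Put
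\[
\tau=-t,\qquad\rho=W_0^{1/m},\qquad\mbox{so that}\quad\max(|y|,\tau^{1/m})\le\rho\le2 .
\]
The number $\rho(y,t)$ is the length over which the profile varies. At each $(y,t)$, we measure functions at this scale, by
\[
[\varphi]_k=\sum_{i+j\le k}\rho^{i+j}|\nabla^j\varphi|_{n+i}.
\]
Leibniz' rule and \eqref{prod} give
\begin{equation}\label{tame}
[\varphi\tilde\varphi]_k\le C\sum_{l=0}^k[\varphi]_l[\tilde\varphi]_{k-l},\qquad\rho[\partial\varphi]_k\le C[\varphi]_{k+1},
\end{equation}
where $\partial$ is any first derivative in $\theta$ or $y$.

Let $Y$ be the Banach space of real invariant functions $f\in Y_0$ which vanish outside $\R^n\times B_1\times(-T_1,0)$ and for which the norm
\[
\|f\|_Y=\sum_{j\le\ell}\|\nabla^jf\|_{\sigma-j,1}+\sum_{j\le m-1}\operatorname*{ess\,sup}_{y,t}\ \tau^{1/2}\rho^{j-m}|\nabla^jf|_n
\]
is finite. Since $\fm\ge1$, we have $\|f\|_{Y_0}\le2\|f\|_Y$.

\subsection{The correction is dominated by the profile}

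\begin{lem}[Relative bound]\label{lemflat}
Let $f\in Y$ and $v=\q Rf$. Then, on $B_1\times(-T_1,0)$,
\[
[v]_m\le C\|f\|_Y\,\rho^m,\qquad[v]_{\ell+1}\le C(\|f\|_Y+\q E_v)\rho^m .
\]
Moreover, $|v|_n(y,0)\le C\|f\|_Y|y|^{m+1}$.
\end{lem}
\begin{proof}
We may assume $\|f\|_Y=1$. By Lemma \ref{lememb}(i),
\begin{equation}\label{supb}
|\nabla^jv|_{n+i}\le C\quad\mbox{for }i+j\le m+1.
\end{equation}
The radius $\lambda$ is at least $\lambda(y)$ on the segment from $0$ to $y$. Hence Taylor's formula and \eqref{flat} give
\[
|\nabla^jv|_n(y,0)\le C|y|^{m+1-j}\quad\mbox{for }j\le m.
\]
For $j\le m-1$, we differentiate $\partial_tv=\Delta v+\eps^2Av+f$ and use \eqref{supb}, to obtain
\[
|\partial_t\nabla^jv|_n\le C+\tau^{-1/2}\rho^{m-j}.
\]
We integrate from $t$ to $0$, noting that $\rho$ decreases in time and that $\tau\le\rho^m$. This gives $|\nabla^jv|_n\le C\rho^{m-j}$. For $j=m$, this bound is contained in \eqref{supb}.

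Interpolating with $|\nabla^jv|_{n+m-j}\le C$, we get $|\nabla^jv|_{n+i}\le C\rho^{m-i-j}$ for $i+j\le m$. This is the bound on $[v]_m$. The other terms of $[v]_{\ell+1}$ have $i+j>m$, so they are at most $C\rho^m\q E_v$.
\end{proof}

\subsection{The nonlinear term}

\begin{prop}[Contraction]\label{propnl}
There are $\eta_0\in(0,1)$ and $C$, independent of $T_1$, with the following property. If $\|f\|_Y,\|\tilde f\|_Y\le\eta_0$, then $\q N(f)=\chi\omega F(\q Rf)\mathbf 1_{(-T_1,0)}$ belongs to $Y$, and
\[
\|\q N(f)\|_Y\le CT_1^{1/20},\qquad\|\q N(f)-\q N(\tilde f)\|_Y\le CT_1^{1/20}\|f-\tilde f\|_Y.
\]
In addition, $|\q Rf|\le W_0/2$ and $|\q N(f)|\le C\rho^{m-2}$ on $\R^n\times B_1\times(-T_1,0)$.
\end{prop}
\begin{proof}
Let $v=\q Rf$ and $\tilde v=\q R\tilde f$, with $f\ne\tilde f$. Put
\[
\q E=1+\frac{\q E_v+\q E_{\tilde v}}{\eta_0}+\frac{\q E_{v-\tilde v}}{\|f-\tilde f\|_Y}.
\]
By Lemma \ref{lememb}(ii), $\|\q E\|_{L^4((-T_1,0);L^2(B_1))}\le C$.

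\medskip
\textbf{Step 1: A pointwise estimate.} Fix $(y,t)$ with $\q E(y,t)<\infty$. On Taylor polynomials of degree $\ell$ at $y$, whose coefficients are functions of $\theta$, consider the norm
\[
\nn\varphi=[\varphi]_{m-1}+\q E^{-1}[\varphi]_\ell .
\]
Since $\ell\le2(m-1)$, each product in \eqref{tame} with $k\le\ell$ has a factor of order at most $m-1$. Therefore $\nn{\varphi\tilde\varphi}\le C\nn\varphi\nn{\tilde\varphi}$, with $C$ independent of $(y,t)$.

The cut-offs and the coefficients have bounded norm. Since $|\nabla^jW_0|\le C\rho^{m-j}$ for all $j$,
\[
\nn{1/W_0}\le C\rho^{-m},\qquad\nn{\nabla W_0}\le C\rho^{m-1},\qquad\nn{\Delta W_0}\le C\rho^{m-2}.
\]
By Lemma \ref{lemflat} and \eqref{tame},
\[
\nn v+\rho\nn{\partial v}\le C\eta_0\rho^m .
\]
The same bound holds for $\tilde v$. It also holds for $v-\tilde v$, with $\eta_0$ replaced by $\|f-\tilde f\|_Y$.

For small $\eta_0$, we thus have $|v|\le W_0/2$, and the series $1/W=W_0^{-1}\sum_k(-v/W_0)^k$ converges in our algebra. With $\tilde W=W_0+\tilde v$, it gives
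\[
\nn{1/W}\le C\rho^{-m},\qquad\nn{1/W-1/\tilde W}\le C\rho^{-m}\|f-\tilde f\|_Y.
\]
Inserting these bounds in \eqref{defF}, we find
\begin{equation}\label{pointF}
\nn{\q N(f)}\le C\rho^{m-2},\qquad\nn{\q N(f)-\q N(\tilde f)}\le C\rho^{m-2}\|f-\tilde f\|_Y .
\end{equation}
Thanks to the factor $\omega$, $\q N(f)$ is square integrable in $\theta$. It is real and invariant by Lemma \ref{lemlift}(iii).

\medskip
\textbf{Step 2: Integration.} Suppose that $\nn\varphi\le\rho^{m-2}$ almost everywhere. Since $\ell+2-m=d+3\le m/5$,
\[
\sum_{j\le\ell}|\nabla^j\varphi|_{\sigma-j}\le\rho^{-\ell}[\varphi]_\ell\le\rho^{-d-3}\q E\le\tau^{-1/5}\q E .
\]
By H\"older's inequality in time, the right side has $L^2$ norm at most $CT_1^{1/20}$. For $j\le m-1$, we also have
\[
\tau^{1/2}\rho^{j-m}|\nabla^j\varphi|_n\le\tau^{1/2}\rho^{-2}\le T_1^{1/2-2/m}\le T_1^{1/20}.
\]
Applying this to the two bounds in \eqref{pointF} proves the proposition.
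\end{proof}

\section{Proof of the main results}\label{secmain}

\subsection{Existence and profile}

\begin{proof}[Proof of Proposition \ref{propV}]
For small $T_1$, the map $\q N$ is a contraction of the closed ball of radius $\eta_0$ in $Y$. Let $f$ be its fixed point and $v=\q Rf$. Then $v$ solves \eqref{eqv} on $\R^n\times B_1\times(-T_1,0)$, and $|v|\le W_0/2$.

By Lemma \ref{lememb}(i), $v$ and its space derivatives up to order two are continuous and bounded. By the equation, $\partial_tv$ is continuous for $-T_1<t<0$. Lemma \ref{lemflat} and the bound on $\q N(f)$ give
\[
|\partial_tv|\le|\Delta v|+|Av|+|f|\le C\rho^{m-2}.
\]
Hence
\begin{equation}\label{err}
|v(\theta,y,t)|\le C|y|^{m+1}+C\tau\rho^{m-2}\le C\rho^{m+1}.
\end{equation}

Take $T=\eps^2T_1/2$. Since $v$ is invariant and $\chi\omega=1$ on $\q F\times B_{1/2}$, formula \eqref{scale} defines a classical solution $V$ of \eqref{eqV} on $\{\dist(x,\Gamma)<\eps/2\}\times(-T,T)$. In these variables $\eps^2W_0=D$. So $D/2\le V\le2D$, and \eqref{err} becomes $|V-D|\le CD^{1+1/m}$, where $C$ now depends on $\eps$.

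Away from $\Gamma\times\{T\}$, $V$ is locally bounded below by a positive constant and has bounded gradient. Interior parabolic regularity then shows that $V$ is smooth there, up to and including time $T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1} and Corollary \ref{cor3}]
Apply Proposition \ref{propV} with $\beta=p/(p-1)$, and put $u=\kappa V^{-\alpha}$. Since $D$ vanishes exactly on $\Gamma\times\{T\}$, item (i) holds. Item (ii) is the estimate on $V-D$, and item (iii) is its value at $t=T$.

For the corollary, take $\beta=1$ and $u=-\log V$ in case (i). In case (ii), take $\beta=r/(r+1)$ and $u=((r+1)V)^{1/(r+1)}$.
\end{proof}

\subsection{Fixed boundary data}

We compare the metric entropy \cite{KT} of the set of solutions with that of the set of shapes. A comparison of this kind was used by Mandache \cite{Ma} for an inverse problem. Step 1 below is the squeezing argument from the theory of attractors \cite{La}.

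\begin{proof}[Proof of Theorem \ref{th2}]
For an integer $M$ and a rational $t_0>0$, let $\q K$ be the class of pairs $(u,\q S)$ satisfying \eqref{equ}, \eqref{bc} and \eqref{finite}, with $\frac3{4M}\le T-t_0\le\frac1M$. There are countably many classes. It is therefore enough to prove that, for each of them, the set $\q H$ of those $h\in\q U$ with $(u,\Gamma_h)\in\q K$ for some $u$ is nowhere dense. Constants may now depend on the class, and $j$ denotes a large integer.

\medskip
\textbf{Step 1: Counting solutions.} Put $t_1=t_0+\frac1{4M}$ and $t_2=t_0+\frac1{2M}$. The solutions in $\q K$ are uniformly bounded on $[t_0,t_2]$. The difference $z$ of two of them vanishes on $\partial\Omega$ and solves $\partial_tz=\Delta z+cz$, with $|c|\le C$ on this interval.

Cut $[t_0,t_1]$ into $j$ steps of length $\vartheta$. Let $\Pi$ be the projector on the Dirichlet eigenfunctions with eigenvalue at most $\vartheta^{-1}\log8$. By Weyl's bound, its rank is at most $Cj^{N/2}$. For large $j$, Duhamel's formula gives
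\[
\|z(t+\vartheta)\|_{L^2}\le\|e^{\vartheta\Delta}z(t)\|_{L^2}+(e^{C\vartheta}-1)\|z(t)\|_{L^2}\le\|\Pi z(t)\|_{L^2}+\tfrac14\|z(t)\|_{L^2}.
\]
Consider a family of solutions whose $L^2$ diameter at time $t$ is at most $\varrho$. It splits into at most $17^{\operatorname{rank}\Pi}$ parts on which $\Pi u(t)$ has diameter at most $\varrho/4$. Each part has diameter at most $\varrho/2$ at time $t+\vartheta$.

We do this at each of the $j$ steps, and then use the smoothing from $L^2$ to $L^\infty$ on $[t_1,t_2]$. We also sort the solutions by their blow-up time. Thus $\q K$ splits into at most $\exp(Cj^{1+N/2})$ parts, such that any two elements of the same part satisfy
\begin{equation}\label{part}
\|u(t_2)-\tilde u(t_2)\|_{L^\infty}\le C2^{-j},\qquad|T-\tilde T|\le2^{-j}.
\end{equation}

\medskip
\textbf{Step 2: Close solutions have close blow-up sets.} Assume \eqref{part}, and put $T_*=\min(T,\tilde T)$ and $M'=pM^{p-1}$. By \eqref{finite}, $|c|\le M'/(T_*-t)$ on $[t_2,T_*)$. The maximum principle gives $\|z(T_*-\tau)\|_{L^\infty}\le C2^{-j}\tau^{-M'}$.

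Choose $\tau=2^{-j/(M'+1)}$. Then this bound is at most $C$, and $T-(T_*-\tau)\le2\tau$. For $a\in\q S$, \eqref{finite} yields
\[
M^{-1}(2\tau)^{-\alpha}-C\le|\tilde u(a,T_*-\tau)|\le M\bigl(1+\dist(a,\tilde{\q S})^{-M}\bigr).
\]
Hence $\dist(a,\tilde{\q S})\le C\tau^{\alpha/M}$. By symmetry, the Hausdorff distance between $\q S$ and $\tilde{\q S}$ is at most $2^{-c_0j}$, for some $c_0>0$.

\medskip
\textbf{Step 3: Counting shapes.} Since $\q U$ is small in $C^1$, the Hausdorff distance between $\Gamma_h$ and $\Gamma_{\tilde h}$ is at least $c_1\|h-\tilde h\|_{L^2}$, for some $c_1>0$.

Suppose that $\q H$ is dense in a ball of radius $\varrho$ in $\q U$. This ball contains a translate of the $L^2$ ball of radius $\varrho e^{-l}$ in the space of harmonics of degree at most $l$. That space has dimension at least $c_2l^k$, with $c_2>0$. By comparing volumes, the ball contains $\exp(c_2l^{k+1})$ points at mutual $L^2$ distance at least $\varrho e^{-2l}$. By density, $\q H$ contains as many points at mutual distance at least $\varrho e^{-2l}/2$.

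Take $j$ equal to a large fixed multiple of $l$. By Step 2, the corresponding solutions lie in different parts of $\q K$. So $c_2l^{k+1}\le Cl^{1+N/2}$ for all large $l$, which contradicts $k>N/2$.
\end{proof}

\section{Proof of the technical statements}\label{sectech}

\subsection{The lifted operators}\label{seclift}

\begin{proof}[Proof of Lemma \ref{lemlift}]
Item (i) is the tubular neighborhood theorem.

Call a vector $(\dot a,\dot\nu)$ tangent to $\q F$ \emph{horizontal} if $\nu^T\dot\nu=0$. There is exactly one horizontal vector above each $\dot a\in T_a\Gamma$. For such a vector,
\[
d\Psi(\dot a,\dot\nu,\dot y)=(\dot a+\dot\nu y)+\nu\dot y,
\]
where the first term is tangent to $\Gamma$ and the second is normal. If $r_0$ is small and $|y|<2r_0$, the map $\dot a\mapsto\dot a+\dot\nu y$ is an automorphism of $T_a\Gamma$. So each $e\in\R^N$ is the image of a unique vector $(H(e),\nu^Te)$ with $H(e)$ horizontal, and $H(e)=0$ if $e$ is normal.

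The standard basis $(e_i)$ thus gives analytic vector fields $Z_i=(H(e_i),\nu^Te_i)$ on $\q F\times B_{2r_0}$. They are invariant by uniqueness, and
\[
\sum_i\nu^Te_i\otimes\nu^Te_i=I,\qquad\sum_iH(e_i)\otimes\nu^Te_i=0.
\]
If $W=V\circ\Psi$ on $\q F\times B_r$, then $(\partial_iV)\circ\Psi=Z_iW$ and $(\Delta V)\circ\Psi=\sum Z_i^2W$. This proves (ii), with
\[
\fa=\sum_iH(e_i)\otimes H(e_i),\qquad(b,b')=\sum_iZ_i(Z_i).
\]
Here $Z_i(Z_i)$ is the derivative along $Z_i$ of the $\R^{n+d}$-valued function $Z_i$. These coefficients, and $\omega=1$, are analytic and equivariant on $\q F\times B_{2r_0}$.

It remains to extend them. We use Cartan's theorem \cite{C}: a real-analytic function on a closed real-analytic submanifold of a Euclidean space is the restriction of a real-analytic function on that space. Place $\q F$ inside a large cube, and view it as a submanifold of the corresponding torus $\mathbb T^n$. The product $\mathbb T^n\times B_{2r_0}$ embeds as a closed analytic submanifold of $\R^{2n+d}$. Hence, for each coefficient $c$, the function $e^{|\theta|^2}c$ extends analytically to $\mathbb T^n\times B_{2r_0}$. For $\omega$ we omit the variable $y$.

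By compactness, this periodic extension is holomorphic and bounded in a uniform complex neighborhood of $\R^n\times\overline{B_{r_0}}$. Multiplying it by $e^{-|\theta|^2}$ gives an extension of $c$. A shift of contour shows that it satisfies (iv) for some $\delta>0$. Finally, we average the extended tensors over $O(d)$. This gives (iii), preserves (iv), and changes nothing on $\q F\times B_{r_0}$.
\end{proof}

\subsection{Embeddings and interior regularity}\label{secemb}

Both proofs rest on the same observation. For fixed $\xi$, the weight $e^{\lambda(y)\Lambda}$ varies by a bounded factor on each ball of radius $1/\Lambda$. We may therefore apply unweighted estimates in the variables $(\Lambda y,\Lambda^2t)$.

\begin{proof}[Proof of Lemma \ref{lememb}]
On $B_1\times(-\infty,0)$, we have the standard inequalities
\begin{align*}
\|z\|_{L^\infty}&\le C\sum_{i\le d}\bigl(\|\nabla^iz\|_{L^2}+\|\partial_t\nabla^iz\|_{L^2}\bigr),\\
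\|z\|_{L^4_tL^2_y}+\|\nabla z\|_{L^4_tL^2_y}&\le C\Bigl(\sum_{i\le2}\|\nabla^iz\|_{L^2}+\|\partial_tz\|_{L^2}\Bigr).
\end{align*}
We apply them to $z=\nabla^j\hat v(\xi,\cdot,\cdot)$, after rescaling, on balls of radius $1/\Lambda$ centered in $\overline{B_1}$.

In the first inequality we take $j\le\ell-d=m+1$. The rescaling costs a factor $\Lambda^{(d+2)/2}$, which turns the index $\sigma+\frac32-j$ into $\sigma-j-\frac{d-1}2$. Squaring and integrating in $\xi$ gives (i). Continuity follows by dominated convergence.

In the second inequality we take $j\le\ell$. The rescaling costs $\Lambda^{1/2}$, which gives the index $\sigma+1-j$ for $\nabla^jv$ and $\sigma-j$ for $\nabla^{j+1}v$. We square, sum over a covering of $B_1$ with bounded overlap, and integrate in $\xi$. Since $4\ge2$, Minkowski's inequality gives (ii).
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemreg}]
Let $B$ be a ball of radius $c/\Lambda$, with $c$ small and fixed, and let $B'$ be the concentric ball of twice the radius. The interior $L^2$ estimate for the heat equation reads
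\[
\bigl\||\partial_tz|+|\nabla^2z|+\Lambda|\nabla z|\bigr\|_{L^2(B\times\R)}\le C\|(\partial_t-\Delta)z\|_{L^2(B'\times\R)}+C\Lambda^2\|z\|_{L^2(B'\times\R)}.
\]
We apply it to $z=\nabla^j\hat v(\xi,\cdot,\cdot)$, using $(\partial_t-\Delta)v=f+\eps^2Av$. We then insert the weight, sum over a covering and integrate in $\xi$. With time integrals taken over $\R$, we obtain, for $2\le r'<r\le3$ and $j\le\ell$,
\begin{multline*}
\|\nabla^{j+1}v\|_{\sigma+\frac12-j,r'}+\|\nabla^{j+2}v\|_{\sigma-\frac12-j,r'}+\|\partial_t\nabla^jv\|_{\sigma-\frac12-j,r'}\\
\le C\|\nabla^jf\|_{\sigma-\frac12-j,r}+C\sum_{i\le j}\|\nabla^iv\|_{\sigma+\frac32-i,r}.
\end{multline*}
For $j=0$, the last sum is at most $C\|Ev\|$. The lemma follows by induction on $j$, with a finite decreasing sequence of radii.
\end{proof}

\subsection{The Carleman estimate}\label{seccarl}

\begin{proof}[Proof of Proposition \ref{propcarl}]
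Put $Q=E^{-1}P^*E$ and $\q B=-\eps^2(EAE^{-1})^*$. Write $\q B=\q B_s+\q B_a$ as the sum of its symmetric and antisymmetric parts. Since $E^{-1}\nabla E=\nabla-\nabla\Phi$, we have
\[
Q=(S+\q B_s)+(-\partial_t+J+\q B_a),\qquad S=-\Delta-|\nabla\Phi|^2,\quad J=2\nabla\Phi\cdot\nabla+\Delta\Phi .
\]
The first bracket is symmetric and commutes with $\partial_t$. The second is antisymmetric. Therefore
\begin{equation}\label{square}
\|Qw\|^2\ge2\re\langle Sw,Jw\rangle+2\re\langle Sw,\q B_aw\rangle+2\re\langle\q B_sw,Jw\rangle+2\re\langle\q B_sw,\q B_aw\rangle .
\end{equation}
We bound the first term from below, and then show that the other three are small.

\medskip
\textbf{Step 1: The main term.} Fix $\xi$ and $t$, and write $w$ for $\hat w(\xi,\cdot,t)\in C_c^\infty(B_3)$. Integration by parts in $y$ gives
\begin{equation}\label{comm}
2\re\int Sw\,\overline{Jw}=\int4\nabla^2\Phi(\nabla w,\nabla\bar w)+\bigl(4\nabla^2\Phi(\nabla\Phi,\nabla\Phi)-\Delta^2\Phi\bigr)|w|^2 .
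\end{equation}
With $z=\Lambda y$ and $q=q(z)$, we have
\[
\nabla^2\Phi\ge(\Lambda^2L^2q^{-3}+\Lambda)I,\qquad|\nabla\Phi|\ge\Lambda|z|/q,\qquad|\Delta^2\Phi|\le C_d\Lambda^4q^{-3},
\]
where $C_d$ does not depend on $L$, by homogeneity. Put
\[
\q I=\int q^{-3}\bigl(|\nabla w|^2+\Lambda^2|z|^2q^{-2}|w|^2\bigr)dy .
\]
Since $\operatorname{div}_z(zq^{-4})=dq^{-4}-4|z|^2q^{-6}$, another integration by parts yields
\[
\Lambda^2\int\bigl(dq^{-4}-4|z|^2q^{-6}\bigr)|w|^2\le2\Lambda\int|z|q^{-4}|w||\nabla w|\le\q I .
\]
As $q\ge1$, it follows that $\Lambda^2\int q^{-4}|w|^2\le5\q I$. Since $q^{-3}\le Lq^{-4}+|z|^2q^{-5}$, we get
\[
\Lambda^2\int q^{-3}|w|^2\le6L\,\q I .
\]
Hence \eqref{comm} is at least
\[
\bigl(\tfrac23L-C_d\bigr)\Lambda^4\int q^{-3}|w|^2+4\Lambda\int|\nabla w|^2+4\Lambda^3\int|z|^2q^{-2}|w|^2 .
\]
We fix $L=\frac32(C_d+1)$. The function $q^{-3}+|z|^2q^{-2}$ is bounded below by a positive constant, and $q$ is comparable to $1+|z|$. Integrating in $\xi$ and $t$, we conclude that, for some $c_*>0$,
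\begin{equation}\label{main}
2\re\langle Sw,Jw\rangle\ge c_*\bigl(\|\Lambda^{1/2}\nabla w\|^2+\|\Lambda^{3/2}\fm w\|^2\bigr).
\end{equation}

\medskip
\textbf{Step 2: The order of $\q B$.} We use the classes $S^j_{1,0}$ in the variables $(\theta,\xi)$. All symbol bounds below are uniform in $y\in B_3$ and in $\eps$. Since $|\partial^\gamma q(z)|\le C_\gamma(1+|z|)^{1-|\gamma|}$, the symbols $\Phi$, $\nabla\Phi$ and $\log E$ have order $1$, and $\Delta\Phi$ has order $2$.

Up to a normalizing constant, the symbol of $EAE^{-1}$ is
\begin{equation}\label{symb}
\sum_{i,j}\xi_i\xi_j\int e^{\mathrm i\eta\cdot\theta}\,\hat\fa_{ij}(\eta,\eps y)\,\frac{E(y,\xi+\eta)}{E(y,\xi)}\,d\eta .
\end{equation}
The derivative of $9\Lambda-\Phi$ with respect to $\Lambda$ lies in $[0,9]$. So the ratio in \eqref{symb} is at most $C(1+|\eta|)^{\sigma+3/2}e^{9\delta|\eta|}$. For any symbol $\varphi(\xi)$ of order $1$, the mean value theorem and Peetre's inequality give
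\[
\bigl|\partial_\xi^\gamma\bigl(\varphi(\xi+\eta)-\varphi(\xi)\bigr)\bigr|\le C_\gamma(1+|\eta|)^{1+|\gamma|}\Lambda(\xi)^{-|\gamma|}.
\]
We apply this to $\log E$ and to $\nabla\Phi$. It shows that the $\xi$-derivatives of order $\gamma$ of the ratio, and of its gradient in $y$, are at most $C_\gamma e^{19\delta|\eta|/2}\Lambda(\xi)^{-|\gamma|}$. By Lemma \ref{lemlift}(iv), the symbol \eqref{symb} and its gradient in $y$ belong to $S^2_{1,0}$.

We now use three facts of the standard calculus \cite[Section 18.1]{H}. Adjoints have the same order. The commutator of scalar operators of orders $j$ and $j'$ has order $j+j'-1$. An operator of order $j$ is bounded from $H^{r+j}$ to $H^r$ for every $r$. In particular, $\q B_s$, $\q B_a$, $\nabla\q B_s$ and $\nabla\q B_a$ have order $2$, with symbols of size $O(\eps^2)$.

\medskip
\textbf{Step 3: The error terms.} By symmetry and antisymmetry,
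\begin{align*}
2\re\langle Sw,\q B_aw\rangle&=2\re\langle\nabla w,(\nabla\q B_a)w\rangle-\langle[|\nabla\Phi|^2,\q B_a]w,w\rangle,\\
2\re\langle\q B_sw,Jw\rangle&=\bigl\langle\bigl(2[\q B_s,\nabla\Phi]\cdot\nabla-2\nabla\Phi\cdot(\nabla\q B_s)+[\q B_s,\Delta\Phi]\bigr)w,w\bigr\rangle,\\
2\re\langle\q B_sw,\q B_aw\rangle&=\langle[\q B_s,\q B_a]w,w\rangle .
\end{align*}
Each term on the right either pairs $\nabla w$ with $w$ through an operator of order $2$, or pairs $w$ with itself through an operator of order $3$. All these operators have size $O(\eps^2)$. The sum of the terms is therefore at most
\[
C\eps^2\bigl(\|\Lambda^{1/2}\nabla w\|^2+\|\Lambda^{3/2}w\|^2\bigr)
\]
in absolute value. For small $\eps$ this is absorbed by \eqref{main}, and \eqref{square} gives the estimate.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{BK} J. Bricmont and A. Kupiainen. Universality in blow-up for nonlinear heat equations. \emph{Nonlinearity} 7 (1994), 539--575.
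\bibitem{C} H. Cartan. Vari\'et\'es analytiques r\'eelles et vari\'et\'es analytiques complexes. \emph{Bull. Soc. Math. France} 85 (1957), 77--99.
\bibitem{CHM} T. Cazenave, Z. Han and Y. Martel. Blowup on an arbitrary compact set for a Schr\"odinger equation with nonlinear source term. arXiv:1906.02983.
\bibitem{CMZ} T. Cazenave, Y. Martel and L. Zhao. Solutions blowing up on any given compact set for the energy subcritical wave equation. arXiv:1812.03949.
\bibitem{CM} X.-Y. Chen and H. Matano. Convergence, asymptotic periodicity, and finite-point blow-up in one-dimensional semilinear heat equations. \emph{J. Differential Equations} 78 (1989), 160--190.
\bibitem{FI} A. V. Fursikov and O. Yu. Imanuvilov. \emph{Controllability of Evolution Equations}. Seoul National University, 1996.
\bibitem{GNZ} T.-E. Ghoul, V. T. Nguyen and H. Zaag. Refined regularity of the blow-up set linked to refined asymptotic behavior for the semilinear heat equation. arXiv:1610.05722.
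\bibitem{GK} Y. Giga and R. V. Kohn. Nondegeneracy of blowup for semilinear heat equations. \emph{Comm. Pure Appl. Math.} 42 (1989), 845--884.
\bibitem{HV} M. A. Herrero and J. J. L. Vel\'azquez. Flat blow-up in one-dimensional semilinear heat equations. \emph{Differential Integral Equations} 5 (1992), 973--997.
\bibitem{H} L. H\"ormander. \emph{The Analysis of Linear Partial Differential Operators III, IV}. Springer, 1985.
\bibitem{HNW} T. Y. Hou, V. T. Nguyen and Y. Wang. $L^2$-based stability of blowup with log correction for semilinear heat equation. Preprint, 2024.
\bibitem{KL} S. Kichenassamy and W. Littman. Blow-up surfaces for nonlinear wave equations, I. \emph{Comm. Partial Differential Equations} 18 (1993), 431--452.
\bibitem{KV} R. Killip and M. Visan. Smooth solutions to the nonlinear wave equation can blow up on Cantor sets. arXiv:1103.5257.
\bibitem{KT} A. N. Kolmogorov and V. M. Tikhomirov. $\eps$-entropy and $\eps$-capacity of sets in function spaces. \emph{Uspekhi Mat. Nauk} 14 (1959), no. 2, 3--86.
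\bibitem{La} O. A. Ladyzhenskaya. On the finiteness of the dimension of bounded invariant sets for the Navier--Stokes equations and other dissipative systems. \emph{Zap. Nauchn. Sem. LOMI} 115 (1982), 137--155.
\bibitem{LR} C. Laurent and L. Rosier. Exact controllability of nonlinear heat equations in spaces of analytic functions. arXiv:1812.06637.
\bibitem{LS} K. Le Balc'h and Ph. Souplet. Blow-up for weakly superlinear heat equations and blow-up controllability of the linear heat equation. arXiv:2606.30279.
\bibitem{LZ} P. Lin and H. Zaag. Feedback controllability for blowup points of the heat equation. arXiv:2107.02436.
\bibitem{Ma} N. Mandache. Exponential instability in an inverse problem for the Schr\"odinger equation. \emph{Inverse Problems} 17 (2001), 1435--1444.
\bibitem{M} F. Merle. Solution of a nonlinear heat equation with arbitrarily given blow-up points. \emph{Comm. Pure Appl. Math.} 45 (1992), 263--300.
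\bibitem{MZ1} F. Merle and H. Zaag. Behavior rigidity near non-isolated blow-up points for the semilinear heat equation. arXiv:2103.12795.
\bibitem{MZ2} F. Merle and H. Zaag. On degenerate blow-up profiles for the subcritical semilinear heat equation. arXiv:2205.06795.
\bibitem{N} L. Nirenberg. An abstract form of the nonlinear Cauchy--Kowalewski theorem. \emph{J. Differential Geom.} 6 (1972), 561--576.
\bibitem{Ta} D. Tataru. Unique continuation for solutions to PDE's; between H\"ormander's theorem and Holmgren's theorem. \emph{Comm. Partial Differential Equations} 20 (1995), 855--884.
\bibitem{Ts} R. Tsiamis. Mean curvature flows with prescribed singular sets. arXiv:2604.14139.
\bibitem{V1} J. J. L. Vel\'azquez. Higher-dimensional blow up for semilinear parabolic equations. \emph{Comm. Partial Differential Equations} 17 (1992), 1567--1596.
\bibitem{V2} J. J. L. Vel\'azquez. Classification of singularities for blowing up solutions in higher dimensions. \emph{Trans. Amer. Math. Soc.} 338 (1993), 441--464.
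\bibitem{V3} J. J. L. Vel\'azquez. Estimates on the $(n-1)$-dimensional Hausdorff measure of the blow-up set for a semilinear heat equation. \emph{Indiana Univ. Math. J.} 42 (1993), 445--476.
\bibitem{W} H. Whitney. Differentiable manifolds. \emph{Ann. of Math.} 37 (1936), 645--680.
\bibitem{Z1} H. Zaag. On the regularity of the blow-up set for semilinear heat equations. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 19 (2002), 505--542.
\bibitem{Z2} H. Zaag. Determination of the curvature of the blow-up set and refined singular behavior for a semilinear heat equation. \emph{Duke Math. J.} 133 (2006), 499--525.
\end{thebibliography}

\end{document}
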